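\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bC}{\mathbb C}\nc{\bR}{\mathbb R}\nc{\bP}{\mathbb P}\nc{\bZ}{\mathbb Z}
\nc{\cA}{\mathcal A}\nc{\cC}{\mathcal C}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}
\nc{\cH}{\mathcal H}\nc{\cL}{\mathcal L}\nc{\cM}{\mathcal M}\nc{\cO}{\mathcal O}
\nc{\cQ}{\mathcal Q}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\dG}{\check G}\nc{\dB}{\check B}\nc{\dT}{\check T}
\nc{\sG}{\mathsf G}\nc{\sB}{\mathsf B}\nc{\sY}{\mathsf Y}
\nc{\tY}{\widetilde{\mathsf Y}}\nc{\St}{\mathsf{St}}\nc{\se}{\mathsf e}
\nc{\Bun}{\on{Bun}}\nc{\Loc}{\on{Loc}}\nc{\Shv}{\on{Shv}}
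\nc{\QCoh}{\on{QCoh}}\nc{\IndCoh}{\on{IndCoh}}\nc{\Coh}{\on{Coh}}
\nc{\Rep}{\on{Rep}}\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Aut}{\on{Aut}}
\nc{\Av}{\on{Av}}\nc{\oblv}{\on{oblv}}\nc{\Eis}{\on{Eis}}\nc{\Wh}{\on{Wh}}
\nc{\Hk}{\on{Hk}}\nc{\Ad}{\on{Ad}}\nc{\ad}{\on{ad}}\nc{\is}{\simeq}

\begin{document}
\title{Geometric Langlands duality for the twistor line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $G$ be a quasi-split real semisimple group of adjoint type. We prove the real geometric Langlands conjecture of Ben-Zvi and Nadler for $G$ on the twistor line, with tame ramification at one closed point: nilpotent sheaves on the moduli stack of real $G$-bundles are equivalent to ind-coherent sheaves on the stack of real Langlands parameters. The equivalence is linear over the affine Hecke category and treats all monodromies at once. As a consequence, the equivariant sheaves on the flag manifold, for every real form in the inner class of $G$, embed fully faithfully into sheaves on the stack of parameters.
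\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Matsuki duality \cite{MUV} expresses the representation theory of a real group $G_\bR$ through $G_\bR$-equivariant sheaves on the flag manifold. Chen \cite{C1} used it to compute the Drinfeld-Gaitsgory and Serre functors of this category. He proposed to carry these ideas over to real bundles on curves of genus zero, with a view to the geometric Langlands program for real groups of Ben-Zvi and Nadler \cite{BN1,BN2,BN3}. The basic conjecture of that program concerns the twistor line. There the equivariant flag manifolds of all the real forms in an inner class appear together, as an open substack of one moduli stack. In this paper we prove the conjecture for groups of adjoint type.

Let $X$ be the twistor line, that is, $\bP^1$ with the real structure $c(t)=-1/\bar t$. Let $G$ be a quasi-split adjoint semisimple group over $\bR$, with Borel subgroup $B=TN$. Let $\Bun$ be the real analytic stack of $G$-bundles on $X$, defined over $\bR$, with a reduction of the fiber at $0$ to $N(\bC)$. The automorphic category is the category
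\[\cM=\Shv_{\mathcal N}(\Bun)\]
of sheaves with nilpotent singular support. The universal monodromic affine Hecke category $\cH$ acts on it by modifications at $0$. It contains Eisenstein sheaves $E_\mu$, indexed by the coweights of $T$.

Let $\dG\rtimes\langle\sigma\rangle$ be the $L$-group, normalized as in Section \ref{conventions}. The stack of Langlands parameters is
\[\Loc=\{y\in\dG\sigma\mid y^2\in\dB\}/\dB=\dB/\dB\underset{\dG/\dG}\times\dG\sigma/\dG.\]
It classifies twisted local systems on the M\"obius band $\bC^\times/c$ with a flag along the boundary. It has a closed substack $i:\dB\sigma/\dB\to\Loc$. By a theorem of Dhillon and Taylor \cite{DT1,DT2}, $\cH$ is the category of ind-coherent sheaves on the Steinberg stack, so it also acts on $\IndCoh(\Loc)$.

\begin{thm}[Theorem \ref{main 2}]\label{intro 1}
There is an equivalence of $\cH$-module categories
\[\Shv_{\mathcal N}(\Bun)\is\IndCoh(\Loc)\]
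which sends $E_\mu$ to $i_*\cO(\mu)$.
\end{thm}

No support condition is needed on the right, since all singular covectors of $\Loc$ are nilpotent. The main step is to identify the generic, or Whittaker, part of $\cM$.

\begin{thm}[Theorem \ref{main 1}]\label{intro 2}
There is an equivalence
$\QCoh(\dB/\dB)\otimes_\cH\cM\is\QCoh(\dG\sigma/\dG)$.
\end{thm}

\begin{remark}
For a complex group regarded as a real group, Theorem \ref{intro 1} is a global form of the theorem of Dhillon and Taylor, which extends Bezrukavnikov's equivalence \cite{B}. Their theorem is our main input. Ben-Zvi and Nadler related $\Loc$ to the parameter spaces of Adams, Barbasch and Vogan, and their conjecture is an affine counterpart of Soergel's Koszul duality conjecture. For the latter in the quasi-split case see \cite{BV,IY}. The Matsuki correspondence for bundles on $X$ is established in \cite{CY}, and a conjectural unramified form of the duality is studied in \cite{C2}. We know of no earlier proof of Theorem \ref{intro 1} for general real groups.
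\end{remark}

\subsection{A coherent realization of sheaves on the flag manifold}
The bundles which become trivial over $\bC$ form an open substack
\[\bigsqcup_{G'\in H^1(\bR,G)}G'(\bR)\backslash G(\bC)/N(\bC)\subset\Bun.\]
Here $G'$ runs over all inner forms of $G$. Extension by zero gives the following.

\begin{corollary}\label{flag}
For every inner form $G'$ of $G$, the category of $G'(\bR)$-equivariant, $T(\bC)$-monodromic sheaves on $G(\bC)/N(\bC)$ embeds fully faithfully into $\IndCoh(\Loc)$, compatibly with the finite Hecke category. Constructible complexes go to coherent complexes.
\end{corollary}

\begin{remark}
The sheaf $\cO_{\Loc}$ comes from the quasi-split form, and its endomorphism ring is $\cO(\dG\sigma)^{\dG}\otimes_{\cO(\dT)^W}\cO(\dT)$. This is an uncompleted analog of the endomorphism theorems of \cite{BV,IY}.
\end{remark}

\subsection{The method}
Carrying a Hecke modification from a point of $X(\bC)$ to its conjugate gives a square root of the monodromy. This extends $\mu\mapsto E_\mu$ to a functor on $\QCoh(\dB\sigma/\dB)$. We show that its generic part factors through direct image along $\pi:\dB\sigma/\dB\to\dG\sigma/\dG$, which is a functional equation for Eisenstein series. An Euler characteristic computation on the flag manifold proves this for $\mu=0$. Since $\pi^!\is\pi^*$, the expected functor is then a direct summand of the actual one. The complement vanishes because Eisenstein sheaves on very unstable strata are indecomposable.

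The local constancy of Hecke functors, and the relation between Wakimoto and Eisenstein sheaves, adapt arguments of Nadler and Yun \cite{NY1,NY2} for complex curves. The rank one analysis follows the pattern of \cite{LV,IY}. Splitting a comparison functor by ambidexterity is an idea from the proof of the unramified geometric Langlands conjecture \cite{ABC}. Passing from perfect to coherent complexes by a boundedness argument goes back to \cite{B}.

\subsection{Further directions}
We do not treat groups which are not adjoint. Adjointness is used throughout, most seriously in Lemmas \ref{alteration}, \ref{central} and \ref{euler}. Theorem \ref{intro 1} also makes it possible to study the question of \cite{C1} about the Drinfeld-Gaitsgory functor for real bundles on the stack $\Loc$. We do not pursue this here.

\section{Sheaves on the moduli stack of real bundles}
\subsection{}\label{conventions}
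Categories are $\bC$-linear dg-categories, functors are derived, and $\Hom$ denotes the complex of morphisms. Sheaves are taken in the analytic topology, with no finiteness condition on stalks. A complex is \emph{coconnective} if its cohomology lies in degrees $\geq0$.

Let $\Lambda$ be the coweight lattice, $W$ the Weyl group and $2\rho$ the sum of the positive roots of $G_\bC$. Put $S=\bC[\Lambda]=\cO(\dT)$. The Galois involution $\sigma$ permutes the fundamental coweights, which form a basis of $\Lambda$. Thus $T$ is a product of copies of $\mathbb G_m$ and $\on{Res}_{\bC/\bR}\mathbb G_m$. We put $m=|W^\sigma|$. The group $\dG$ is simply connected. The roots of $\dB$ are the negative ones, so that $\cO(\mu)$ is globally generated on $\dG/\dB$ for dominant $\mu$. The letter $V$ denotes a finite-dimensional representation of $\dG$.

Complex conjugation identifies the affine Grassmannians at $u$ and $c(u)$. It induces a tensor involution $V\mapsto V^\sigma$ of the Satake category, which preserves global cohomology and permutes the weight functors by $\sigma$. We form the $L$-group with the resulting involution $\sigma$ of $(\dG,\dB,\dT)$. It equals $\Ad(s)\sigma_0$, where $\sigma_0$ is the pinned involution and $s\in\dT$ has $s\sigma_0(s)$ central. The map $g\sigma\mapsto gs\sigma_0$ changes $y^2$ by this central element, so $\sigma_0$ gives the same stack $\Loc$.

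\subsection{Points and lines}
Let $I^+\subset G(\bC[[t]])$ be the preimage of $N(\bC)$. The group $G(\bC((t)))$ acts on real bundles trivialized on the formal disc at $0$, by regluing at $0$ and conjugately at $\infty$. The quotient by $I^+$ is $\Bun$.

By a \emph{point} we mean an isomorphism class $x$ of real bundles $\cE$ with a flag at $0$. Over $\bC$ this is a bundle on $\bP^1$ with flags at $0$ and $\infty$. By the Birkhoff decomposition, its automorphism group $\Aut_x$ is a connected solvable algebraic group. A maximal $\bR$-torus $T_x\subset\Aut_x$ is identified over $\bC$ with $T$ by the flag at $0$. It splits $\ad\cE$ into a Cartan part and root line bundles $\cL_\alpha$. Conjugation acts on the roots, and $\deg\cL_{\bar\alpha}=\deg\cL_\alpha$.

The \emph{affine roots} are the lines $\bC t^ke_\alpha$, where $e_\alpha$ trivializes $\cL_\alpha$ over $\bC^\times$. The positive ones are those in the Iwahori subalgebra at $0$. Conjugation acts on them by $a\mapsto\bar a$, and the roots of $\Aut_x$ are the $a>0$ with $\bar a>0$. We call $a$ \emph{real} if $\bar a=a$ and \emph{complex} if $\bar a\neq\pm a$. If $\bar a=-a$, we call $a$ \emph{compact} or \emph{noncompact} according as $\pm a$ generate $\mathfrak{su}(2)$ or $\mathfrak{su}(1,1)$.

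The $T$-bundles on $X$ are classified by the coinvariants $\Lambda_\sigma$. The bundle attached to $\mu\in\Lambda$ has $\deg\cL_\alpha=\langle\alpha,\mu+\sigma\mu\rangle$. Let $x_\mu$ be the induced $G$-bundle with the flag $B$. Let $d(x)$ be the codimension of a maximal compact subgroup in $\Aut_x(\bR)$, and put
\[n(x)=\tfrac12\bigl(d(x)-d(x_0)\bigr).\]
Counting sections of the $\cL_\alpha$ gives
\begin{equation}\label{n}
n(x_\mu)=\begin{cases}\langle2\rho,\mu\rangle&\text{for $\mu$ dominant},\\
-\langle2\rho,\mu\rangle-\ell(w_0)&\text{for $-\mu$ strictly dominant}.\end{cases}
\end{equation}

\begin{lemma}\label{lines}
Let $a$ be a simple affine root, and let $L\is\bP^1(\bC)$ be the line of modifications of $x$ of type $a$. It is divided into isomorphism classes as follows.
\begin{enumerate}
\item If $a$ is complex, the classes are a point and its complement. The former is $x$ if and only if $\bar a>0$.
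\item If $a$ is compact, there is one class.
\item Otherwise one class is a circle, and the two complementary discs form one or two classes. The circle contains $x$ if and only if $a$ is real.
\end{enumerate}
Call the point in \textup{(1)} and the circle in \textup{(3)} the small class. The value of $n$ on the small class exceeds its value on the rest of $L$ by one. In \textup{(3)} the same holds for the split rank of the maximal torus.
\end{lemma}
\begin{proof}
The classes are the orbits of the group $P$ of real automorphisms of the underlying parahoric bundle. The roots of $P$ are the $b$ such that each of $b,\bar b$ is positive or equal to $-a$. If $a$ is complex, exactly one of $\pm a$ occurs. Then $P$ fixes a point of $L$ and contains all translations of the complement. Otherwise $P$ acts through an open subgroup of a real form of $\on{PGL}_2$. This gives the list and the claim on split ranks. In passing from $P$ to a stabilizer, the codimension of a maximal compact subgroup is unchanged for the point and the circle, and drops by two for the plane and the discs.
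\end{proof}

\begin{lemma}\label{descent}
If $\bar a>0$ for every finite simple root $a$, then $x=x_\mu$ with $\mu$ dominant.
\end{lemma}
\begin{proof}
The hypothesis says that for each simple $\alpha$ either $\deg\cL_\alpha>0$, or $\deg\cL_\alpha=0$ and $\bar\alpha>0$. So negative roots have degree $\leq0$, and $\bar\alpha>0$ in both cases. The positive roots therefore define a real $B$-reduction, which is split by $T_x$ and has dominant degree.
\end{proof}

Hence any other point has a finite simple root which is either compact, or whose small class is a smaller $\Aut(\cE)$-orbit of flags in the same bundle. This allows induction on the dimension of the orbit.

\subsection{Nilpotent sheaves}
A covector on $\Bun$ is a real section of $\ad\cE\otimes\omega(0+\infty)$ whose residue at $0$ preserves the flag. Its characteristic polynomial is constant, so it is nilpotent exactly when this residue is. Thus $\cM$ consists of the sheaves which are locally constant on each stratum $\Bun_x=\Aut_x(\bR)\backslash T(\bC)$. We write $F_x$ for the stalk of $F$ at a point of $\Bun_x$.

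The stratum is homotopy equivalent to the group $T(\bC)/T_x(\bR)$. So locally constant complexes on it are modules over $R_x=\bC[\pi_1(\Bun_x)]$, a Laurent polynomial ring which is finite over $S$. Let $D_x\in\cM$ be the extension by zero of the universal local system $R_x$.

Locally the strata form a finite semi-algebraic stratification by orbits. A compatible triangulation shows that stalks and costalks commute with limits and colimits in $\cM$. Up to a shift, $\Hom(D_x,F)$ is the costalk of $F$ at $x$. So the $D_x$ are compact generators of $\cM$. In particular, a compact object is bounded and is nonzero on finitely many strata.

We write $\Bun^0=G(\bR)\backslash G(\bC)/N(\bC)$ for the open substack where the bundle is trivial over $\bR$. Its closed stratum is $\Bun_{x_0}$.

\section{The twisted Grothendieck alteration}
Put $\sY=\dG\sigma/\dG$ and $\tY=\dB\sigma/\dB$, and let $\pi:\tY\to\sY$ be the natural projective map. Both stacks are smooth of dimension zero with trivial canonical bundle, so
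\begin{equation}\label{ambi}\pi^!\is\pi^*.\end{equation}
Put $R=\cO(\dT\sigma)^{\dT}\is\bC[\Lambda^\sigma]$ and $R_0=\cO(\dG\sigma)^{\dG}$. Every closed orbit in $\dG\sigma$ meets $\dT\sigma$, and $R_0=R^{W^\sigma}$ is a polynomial ring \cite{Mo,Sp}. So $R$ is a projective $R_0$-module of rank $m$.

\begin{lemma}\label{alteration}
\begin{enumerate}
\item $\Gamma(\tY,\cO)=R$, and $\Gamma(\tY,\cO(\mu))=0$ if $\langle2\rho,\mu\rangle>0$.
\item $\pi_*\cO\is R\otimes_{R_0}\cO_\sY$.
\item If $\cQ\in\QCoh(\sY)$ is bounded below and $\Gamma(\sY,\cQ\otimes\pi_*\cO(\mu))=0$ for all dominant $\mu$, then $\cQ=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cocharacter $2\rho$ of $\dT$ acts on $\cO(\dB\sigma)\otimes\bigwedge\check\fn^*$ with weights $\geq0$, and the part of weight zero is $\cO(\dT\sigma)$. This proves (1).

Let $y\in\dT\sigma$. Its centralizer $H\subset\dG$ is connected reductive \cite{St}, with maximal torus $\dT^\sigma$ and weight lattice $\Lambda_\sigma$. Choose a faithful representation of $H$ and an equivariant projection $\on{pr}$ from its endomorphisms to $\fh$. By Luna's theorem, on a small saturated affine neighborhood $U$ of $1\in H$, the maps $g\mapsto gy$ and $g\mapsto\on{pr}(g-1)$ give maps
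\[\sY\longleftarrow U/H\longrightarrow\fh/H\]
which are base changes of \'etale maps of invariant-theoretic quotients. Each component of $(\dG/\dB)^y$ is a flag variety of $H$. After shrinking $U$, the pullback of $\pi$ to $U$ is the disjoint union, over these components, of the pullbacks of the Grothendieck alteration $\pi_H:\tilde\fh\to\fh$. Indeed, both are smooth and contain the union of the alterations of the group $H$ as a closed subvariety of full dimension, which includes the fiber over $1$.

Let $\nu$ be a dominant weight of $H$, and let $V_\nu$ be the irreducible $H$-module. We claim:
\begin{itemize}
\item[$(*)$] $\pi_{H*}\cO(\nu)$ has a finite filtration whose graded pieces are $V_\nu\otimes\cO$, unshifted and occurring at least once, and shifts of $V_{\nu'}\otimes\cO$ with $|\nu'+\rho_H|<|\nu+\rho_H|$.
\end{itemize}
The Koszul resolution of $\tilde\fh\subset\fh\times H/B_H$ filters $\cO(\nu)$ by the $\cO(\nu-\gamma)[k]$, where $\gamma$ is a sum of $k$ distinct positive roots. Since $\rho_H-\gamma$ lies in the convex hull of $W_H\rho_H$, we have $|\nu+\rho_H-\gamma|\leq|\nu+\rho_H|$. Equality forces $\rho_H-\gamma=w\rho_H$ with $w\nu=\nu$, and then $k=\ell(w)$. So $(*)$ follows from the Borel-Weil-Bott theorem.

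For $\nu=0$ no $\nu'$ can occur. Hence $\pi_*\cO$ is a trivial bundle \'etale locally on $\on{Spec}R_0$, which with (1) gives (2).

For (3), suppose that $\cQ$ is nonzero on some $U/H$. Choose $\nu$ with $|\nu+\rho_H|$ minimal such that $\Gamma(U/H,\cQ\otimes V_\nu)\neq0$. By $(*)$, the complex $\Gamma(U/H,\cQ\otimes\pi_{H*}\cO(\nu))$ is an iterated extension of copies of this complex. It is nonzero, as one sees in the lowest degree. Choose $w\in W^\sigma$ such that $w^{-1}\nu$ is the class of a dominant $\mu\in\Lambda$. On the component of $(\dG/\dB)^y$ through $w\dB$, the bundle $\cO(\mu)$ is globally generated and has weight $\nu$ at $w\dB$. So it is $\cO(\nu)$, and on $U/H$ the complex $\pi_{H*}\cO(\nu)$ is a summand of $\pi_*\cO(\mu)$. By flat base change this contradicts the hypothesis.
\end{proof}

\section{The affine Hecke category}
\subsection{}
Let $\cH$ be the category of sheaves on $I^+\backslash G(\bC((t)))/I^+$ which are locally constant on the Bruhat strata. For $w$ in the extended affine Weyl group, let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the universal local system, shifted so that $\Delta_1$ is the unit and $\nabla_w$ is inverse to $\Delta_{w^{-1}}$. The $\Delta_w$ are invertible compact generators, so $\cH$ is rigid. For $b\in\Bun$, let $C_w(b)\is\bC^{\ell(w)}$ be the space of modifications $b'$ with $b\in I^+\dot wI^+b'$. The action on $\cM$ satisfies
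\begin{equation}\label{stalk}
(\Delta_w*F)_b=\Gamma_c(C_w(b),F)[\ell(w)].
\end{equation}
By adjunction, the costalk of $\nabla_w*F$ at $b$ is, up to a shift, the cohomology of the $!$-pullback of $F$ to $C_w(b)$. For a simple reflection, $C_w(b)$ is the line $L$ of Lemma \ref{lines} with its base point removed.

The Wakimoto sheaves $J_\mu$ are determined by $J_\mu*J_\nu\is J_{\mu+\nu}$ and $J_\mu=\nabla_{t^\mu}$ for dominant $\mu$, as in \cite{AB}. Let $Z_V$ be Gaitsgory's central sheaves \cite{G1}, defined by nearby cycles, in their universal monodromic form \cite{DT1}. Let $\Xi$ be the big tilting sheaf \cite{T}. It has a filtration with graded pieces $\Delta_w$, and one with graded pieces $\nabla_w$, in which each $w\in W$ occurs once. Also $\Delta_w*\Xi\is\Xi\is\Xi*\Delta_w$ for $w\in W$.

Put $\sG=\dG/\dG$, $\sB=\dB/\dB$ and $\St=\sB\times_\sG\sB$.

\begin{thm}[Dhillon-Taylor \cite{DT1,DT2}]\label{DT}
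There is a monoidal equivalence $\IndCoh(\St)\is\cH$ which sends $\cO_\St$ to $\Xi$. The induced diagonal functor $\QCoh(\sB)\to\cH$ sends $\cO(\mu)$ to $J_\mu$, and $S=\cO(\sB)$ acts by the monodromy along $T(\bC)$. Its restriction to $\Rep\dG$ is the monoidal functor $V\mapsto Z_V$, and the tautological automorphism of $V\otimes\cO$ goes to the monodromy of nearby cycles.
\end{thm}

In particular $\cH$ is an algebra over $\QCoh(\sG)$, and $Z_V$ is filtered by Wakimoto sheaves.

\begin{lemma}\label{central}
The isomorphism $Z_V*\Xi\is\Xi*Z_V$ given by this algebra structure agrees with Gaitsgory's centrality isomorphism.
\end{lemma}
\begin{proof}
Their ratio is an automorphism $g_V$ of $V\otimes\cO_\St$. The stack $\St$ is reduced and its components dominate $\dT$. Over the generic point of $\dT$ we have $\Xi=\bigoplus\Delta_w$, and both structures give monoidal isomorphisms from $Z$ to $\Delta_w*Z*\Delta_w^{-1}$. So $g_V$ is multiplicative in $V$. It therefore comes from an equivariant morphism $g$ from the Steinberg variety to $\dG$, which is trivial on the diagonal component.

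Restrict $g$ to the triples $(s,\dB,w\dB)$ with $s\in\dT$. Since $g$ is constant on connected projective varieties, its value is central in the centralizer of $s$. We get a morphism $\dT\to\dT$ which preserves the kernel of every root. It has the form $s\mapsto z_ws^{k_w}$, where $z_w$ is central and $k_w$ is an integer on each simple factor. By density the same formula holds on the component indexed by $w$. All components contain the regular unipotent locus, so $z_w=1$ and $k_w=0$.
\end{proof}

\subsection{The generic category}\label{generic}
Put $\cC=\QCoh(\sB)\otimes_\cH\cM$, a module over $\QCoh(\sG)$. Direct and inverse image along a projection $\St\to\sB$ induce $\QCoh(\sG)$-linear functors
\[\Av:\cM\to\cC,\qquad\oblv:\cC\to\cM.\]
Continuous adjoints of module functors over a rigid category are module functors. So \eqref{ambi} and Lemma \ref{alteration}(2), for trivial $\sigma$, show that $\Av$ and $\oblv$ are adjoint on both sides, and that
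\begin{equation}\label{monads}
\oblv\circ\Av\is\Xi*(-),\qquad\Av\circ\oblv\is S\otimes_{S^W}(-).
\end{equation}
Both functors preserve compact objects, and $\oblv$ is faithful on homotopy categories.

The functor $\IndCoh(\St)\to\QCoh(\St)=\QCoh(\sB)\otimes_{\QCoh(\sG)}\QCoh(\sB)$ has a fully faithful left adjoint. Tensoring with $\cM$ gives an $\cH$-linear functor
\begin{equation}\label{tau}
\tau:\cM\to\QCoh(\sB)\otimes_{\QCoh(\sG)}\cC
\end{equation}
with a fully faithful left adjoint $\tau^L$. The object $\tau F$ is the kernel of the functor $\QCoh(\sB)\to\cC$, $\cF\mapsto\Av(\cF*F)$. The cone of $\tau^L\tau F\to F$ is $\kappa*F$, where $\kappa\in\IndCoh(\St)$ maps to zero in $\QCoh(\St)$. Thus $\kappa$ lies in $\IndCoh(\St)^{\leq k}$ for every $k$.

\section{Eisenstein sheaves}
\subsection{}
Let $\cM^{\geq0}$ consist of the $F$ such that $F_x$ lies in degrees $\geq n(x)$ for every $x$.

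\begin{lemma}\label{exact}
The functors $\Delta_w*(-)$ and $\Xi*(-)$ preserve $\cM^{\geq0}$.
\end{lemma}
\begin{proof}
Elements of length zero act by automorphisms which preserve $n$. So it suffices to treat a simple reflection. By \eqref{stalk} we must show that $\Gamma_c(L\setminus\{x\},F)$ lies in degrees $\geq n(x)+1$. Use the decomposition of Lemma \ref{lines}. Pieces on which $n=n(x)+1$ satisfy the bound. Pieces on which $n=n(x)$ have no compact component, so they gain one degree. Pieces on which $n=n(x)-1$ are open $2$-cells, so they gain two.
\end{proof}

Define
\[E_\mu=J_\mu*D_{x_0}\in\cM,\qquad e_\mu=\Av(E_\mu)\in\cC.\]

\begin{proposition}\label{Eis}
\begin{enumerate}
\item If $\mu$ is dominant, then $E_\mu\is D_{x_\mu}[-n(x_\mu)]$.
\item For all $\mu$ we have $E_\mu\in\cM^{\geq0}$, and $\Hom(E_\mu,F)$ is coconnective for $F\in\cM^{\geq0}$.
\item If $\langle2\rho,\mu\rangle>0$, then $\Hom(E_0,E_\mu)=0$ and $\Hom(e_0,e_\mu)=0$.
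\item If $\mu$ is strictly dominant, then $e_\mu$ is indecomposable.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Bun_B^\mu$ and $\Bun_T^\mu$ be the components of degree $\mu$ of the analogs of $\Bun$ for $B$ and $T$. We have maps $p:\Bun_B^\mu\to\Bun$ and $q:\Bun_B^\mu\to\Bun_T^\mu$. Let $\cL$ be the universal local system on $\Bun_T^\mu$. We first show that
\begin{equation}\label{pq}
E_\mu\is p_!q^*\cL[-\langle2\rho,\mu\rangle].
\end{equation}
Put $I_B^+=I^+\cap B(\bC((t)))$. For dominant $\lambda$ we have
\[I^+t^{-\lambda}I^+=I^+t^{-\lambda}I_B^+,\qquad I_B^+t^{-\lambda}I_B^+=t^{-\lambda}I_B^+.\]
By the first equality, the correspondence defining $\Delta_{t^{-\lambda}}$ pulls back along $p$ to the analogous correspondence for $B$. By the second, the latter maps isomorphically onto $\Bun_B^{\mu-\lambda}$. Hence $J_{-\lambda}=\Delta_{t^{-\lambda}}$ carries the right side of \eqref{pq} for $\mu$ to the right side for $\mu-\lambda$. For dominant $\mu$, every $B$-bundle of degree $\mu$ splits and $p$ is an isomorphism onto $\Bun_{x_\mu}$. In particular \eqref{pq} holds for $\mu=0$. It follows for all $\mu$ because $J_{-\lambda}$ is invertible. With \eqref{n} this gives (1).

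The first claim of (2) follows from (1) and Lemma \ref{exact}, since $E_\mu=\Delta_{t^{-\lambda}}*E_{\mu+\lambda}$. For the second, we have $\Hom(E_\mu,F)=\Hom(E_{\mu-\lambda},\Delta_{t^{-\lambda}}*F)$, so we may assume that $-\mu$ is strictly dominant. Then $H^1(\cL_{-\alpha}(-0-\infty))=0$ for $\alpha>0$. Thus $p$ is smooth, of real relative dimension $-2\langle2\rho,\mu\rangle-\ell(w_0)$. The sheaf $\cL$ is the $!$-direct image of $\bC$ from the contractible universal cover of $\Bun_T^\mu$, and a fiber $\mathbb A$ of $q$ is a real affine space. By \eqref{pq} and \eqref{n},
\[\Hom(E_\mu,F)\is\Gamma(\mathbb A,p^*F)[n(x_\mu)].\]
A regular one-parameter subgroup $\bR_{>0}\subset T(\bR)$ contracts $\mathbb A$ to the split bundle, and $p^*F$ is locally constant along its orbits. So this complex is $F_{x_\mu}[n(x_\mu)]$, which is coconnective.

In (3), a $B$-reduction of degree $\mu$ gives a subbundle of $\ad\cE$ of positive degree. So $E_\mu$ and $\Xi*E_\mu$ vanish on the open substack $\Bun^0$, from which $E_0$ is extended by zero.

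In (4), the flag of $x_\mu$ is fixed by all automorphisms of the bundle. By \eqref{stalk}, $\Delta_w*E_\mu$ has zero stalk at $x_\mu$ for $1\neq w\in W$. It is extended by zero from the flags in this bundle, among which $x_\mu$ is closed. Hence $\Hom(E_\mu,\nabla_{w^{-1}}*E_\mu)=\Hom(\Delta_w*E_\mu,E_\mu)=0$. Therefore $\End(e_\mu)=\Hom(E_\mu,\Xi*E_\mu)$ is free of rank one over the domain $\End(E_\mu)=R_{x_\mu}$. So it has no nontrivial idempotent.
\end{proof}

\subsection{Generation}
\begin{proposition}\label{generation}
\begin{enumerate}
\item The $e_\mu$ with $\mu$ dominant generate $\cC$.
\item The $h*E_0$ with $h\in\cH$ compact generate $\cM$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal K$ be a class of objects of $\cM$ which is stable under $\nabla_s*(-)$ for a simple reflection $s$. Call a point \emph{null} if all objects of $\mathcal K$ have zero costalk there. Let $L$ be a line of type $s$. If its small class is null, then the costalk of $\nabla_s*F$ on that class is, up to a shift, the sum of the costalks of $F$ on the open cells of $L$. So all of $L$ is null. In case (1) of Lemma \ref{lines}, if the open class is null, then the costalk of $\nabla_s*F$ there is a shift of the costalk of $F$ at the small class. So again all of $L$ is null.

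(1) Let $f\in\cC$ be right orthogonal to these $e_\mu$. Take for $\mathcal K$ the isomorphism class of $F=\Xi*\oblv(f)\is\oblv(f)^{\oplus|W|}$, which is stable under $\nabla_s$ for finite $s$. The $x_\mu$ with $\mu$ dominant are null by Proposition \ref{Eis}(1). If $x$ has a compact finite simple root, with reflection $s$, then $\Delta_s*D_x\is D_x[-1]$. So the bounded complex $\Xi*D_x$ is isomorphic to its own shift, and vanishes. Since $\Xi*(-)$ is self-adjoint, $x$ is null. By Lemma \ref{descent} and induction, all points are null. Thus $F=0$ and $f=0$.

(2) Take for $\mathcal K$ the right orthogonal of these objects. It is stable under $\cH$ by rigidity, and the $x_\mu$ with $\mu$ dominant are null. We use descending induction on the split rank of $T_x$. Suppose that no root of $T_x$ satisfies $\bar\alpha=-\alpha$. Passing to the small class of a complex root preserves $T_x$, so by Lemma \ref{descent} such steps lead from $x$ to a dominant $x_\mu$. Hence $x$ is null.

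Suppose that $\bar\alpha=-\alpha$. Then $\cL_\alpha$ has degree zero, and we take $e_\alpha$ to be a global section. The conjugate of $t^ke_\alpha$ is $(-1)^kt^{-k}\bar e_\alpha$. So these affine roots are alternately compact and noncompact. Modifying $x$ by the affine Weyl group of $T_x$ gives one point for each alcove, all with the same torus and the same conjugation on affine roots. Follow a gallery from the alcove of $x$ until it first reaches a noncompact wall. Crossing a real or compact wall does not change the isomorphism class. Crossing a complex wall does not affect being null. At the noncompact wall the small class has larger split rank, so it is null by induction. Hence $x$ is null.
\end{proof}

\section{A square root of the monodromy}
\subsection{}
Consider the stack of quadruples $(b,b',u,\phi)$, where $b,b'\in\Bun$, $u\in\bC^\times$, and $\phi$ is a real isomorphism between $b$ and $b'$ away from $u$ and $c(u)$. Let $r$ and $r'$ be its projections to $(b,u)$ and $(b',u)$. The Satake sheaf $\on{IC}_V$ at $u$ defines
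\[\Hk_V(F)=r_!\bigl(r'^*(F\boxtimes\bC)\otimes\on{IC}_V\bigr)\in\Shv(\Bun\times\bC^\times).\]
Write $\Hk_{V,u}(F)$ for the fiber at $u$. By the definition of $\sigma$ we have $\Hk_{V,c(u)}=\Hk_{V^\sigma,u}$.

\begin{lemma}\label{constant}
For compact $F\in\cM$, the sheaf $\Hk_V(F)$ is locally constant along $\bC^\times$.
\end{lemma}
\begin{proof}
We follow \cite{NY1}. The map $r'$ is locally a product with the affine Grassmannian, compatibly with the Schubert strata, and $r$ is proper on the support of $\on{IC}_V$. Let $(\theta,\xi)$ lie in the singular support of $\Hk_V(F)$. The estimates for external products and proper direct images \cite[Section 5.4]{KS} give a nilpotent $\theta'$ such that $r^*(\theta,\xi)=r'^*(\theta',0)$ on the tangent space of some Schubert stratum, say of type $\nu$.

Pair this equation with the deformations which reglue $b$ and $b'$ in the same way at another closed point. This shows that $\theta=\theta'$ generically, so $\theta$ is nilpotent. Choose a coordinate $z$ centered at $u$ and trivializations in which $\phi=z^\nu$. Replacing $z^\nu$ by $(z-\epsilon)^\nu$ moves $u$, fixes $b'$, and changes $b$ by the cocycle $\pm\epsilon\nu/z$ and its conjugate. So $\xi(\epsilon)$ is a constant multiple of $\on{Re}\bigl(\epsilon\langle\theta(u),\nu\rangle\bigr)$. Since $\theta$ is regular for both bundles, $\theta(u)$ lies in the parabolic subalgebra defined by $\nu$. It is nilpotent, so $\langle\theta(u),\nu\rangle=0$. Thus $\xi=0$, which gives the lemma by \cite[Proposition 5.4.5]{KS}.
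\end{proof}

Now let $u$ tend to $0$ in the family which defines $Z_V$. Nearby cycles commute with external products, with proper direct images, and with direct images along torus bundles for sheaves locally constant on the fibers. So the nearby cycles of $\Hk_V(F)$ are $Z_V*F$. By Lemma \ref{constant} we get
\[Z_V*F\is\Hk_{V,1}(F),\]
and the monodromy of $Z_V$ becomes transport around the unit circle. The monoidal and central structures of $Z$ are defined by the same nearby cycles \cite{G1}. They become the convolution of Satake sheaves, and the commutation of modifications at $1$ with modifications at $0$.

Transport along the first half of the circle, from $1$ to $c(1)=-1$, gives isomorphisms
\[y_V:Z_V*F\longrightarrow Z_{V^\sigma}*F,\]
natural in $V$ and in compact $F$. They have the following properties in the homotopy category.
\begin{enumerate}
\item[(a)] $y_{V^\sigma}y_V$ is the tautological automorphism, since $c$ carries the first half of the circle to the second.
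\item[(b)] $y_{V\otimes V'}$ is the composite of $y_V$ and $y_{V'}$, since $\Hk_{V,u}\Hk_{V',u'}(F)$ is locally constant in $(u,u')$.
\item[(c)] $y_V$ commutes with $Z_{V'}*(-)$ and $\Xi*(-)$, for the $\Rep\dG$-linear structures coming from Theorem \ref{DT}.
\end{enumerate}
For (c), note that $y_V$ commutes with $\cH$ for Gaitsgory's central structure. For $\Xi$ we then use Lemma \ref{central}. For $Z_{V'}$, this central structure is the commutativity constraint \cite{G2}, up to the usual parity sign, which is the same for $V$ and $V^\sigma$.

\subsection{The Eisenstein functor}
We regard $\tY$ as affine over $\sB$, and $\sY$ as affine over $\sG$, by $y\mapsto y^2$.

\begin{proposition}\label{functor}
\begin{enumerate}
\item There is a $\QCoh(\sB)$-linear functor $\Eis:\QCoh(\tY)\to\cM$ with $\Eis(\cO(\mu))=E_\mu$. It induces an isomorphism $R\is\End(E_0)$.
\item Put $\se=\Av\circ\Eis$. Evaluation at $\cO$ identifies the ring $H^0\End(\se\circ\pi^*)$ of $\QCoh(\sG)$-linear endomorphisms with $H^0\End(e_0)$. In particular $R_0$ is central in the latter.
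\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\cA\in\QCoh(\sB)$ be the internal endomorphism algebra of $E_0$. For every $\dB$-module $M$, the complex $\Gamma(\sB,M\otimes\cA)=\Hom(E_0,M*E_0)$ is coconnective by Proposition \ref{Eis}(2). Taking the regular representation shows that $\cA$ is coconnective.

The maps $y_V$ for $F=E_0$ are elements of $(V^*\otimes V^\sigma\otimes H^0\cA)^{\dB}$, natural in $V$. Their matrix coefficients define a $\dB$-equivariant linear map $\cO(\dG\sigma)\to H^0\cA$. It is a ring homomorphism by (b) and (c).

Let $V_{\leq k}\subset V$ be the $\dB$-submodule spanned by the weights $\mu$ with $\langle2\rho,\mu\rangle\leq k$. By Proposition \ref{Eis}(3),
\[\Hom\bigl(V_{\leq k}*E_0,\ (V^\sigma/V^\sigma_{\leq k})*E_0\bigr)=0.\]
The corresponding matrix coefficients generate the ideal of $\dB\sigma$. So we obtain $\cO(\dB\sigma)\to H^0\cA$, which is a map of $\cO(\dB)$-algebras by (a). Compose it with the algebra map $H^0\cA=\tau^{\leq0}\cA\to\cA$. This makes $E_0$ a module over the algebra $\cO(\dB\sigma)\in\QCoh(\sB)$, which is the same as giving the functor $\Eis$.

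By the description of $T$, the lattice $\pi_1(T(\bC)/T(\bR))$ is $\Lambda^\sigma$, and $\Lambda$ maps to it by $1+\sigma$. So $R\to\End(E_0)$ is an $S$-algebra map between two copies of $\bC[\Lambda^\sigma]$. It sends monomials to scalar multiples of monomials. The induced endomorphism of $\Lambda^\sigma$ is the identity on the sublattice $(1+\sigma)\Lambda$ of finite index. Hence the map is an isomorphism.

(2) The functor $\se\circ\pi^*$ corresponds to $e_0$, viewed as a module over $\cO'=\cO(\dG\sigma)\in\QCoh(\sG)$. Its endomorphism complex is the totalization of the complexes $\Hom(\cO'^{\otimes k}\otimes e_0,e_0)$. These are coconnective, because $\cO'^{\otimes k}$ is a colimit of bundles $V\otimes\cO$, and
\begin{equation}\label{coconn}
\Hom(V\otimes e_0,e_0)=\Hom(Z_V*E_0,\Xi*E_0)\quad\text{is coconnective}
\end{equation}
by Lemma \ref{exact} and Proposition \ref{Eis}(2). So $H^0\End(\se\circ\pi^*)$ is the subring of $H^0\End(e_0)$ commuting with all $\Av(y_V)$. Commutation may be checked after the faithful functor $\oblv$. By (c), this functor turns $\Av(y_V)$ into the map $y_V$ for $F=\Xi*E_0$. That map commutes with all endomorphisms of $F$ by naturality.
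\end{proof}

\section{Endomorphisms of the generic principal series}
In this section we prove the following.

\begin{proposition}\label{matrix}
The algebra $A=\End(e_0)$ is concentrated in degree zero. There is an isomorphism $A\is\End_{R_0}(R)$ which is the identity on $R$.
\end{proposition}

We work in the category $\cM^0\subset\cM$ of sheaves extended by zero from $\Bun^0$. The points of $\Bun^0$ are the $G(\bR)$-orbits on the flag manifold, and $n$ is integral on them by Lemmas \ref{lines} and \ref{descent}. Write $C_w$ for the Bruhat cells centered at $B$. The closed orbit $O_0$ meets $C_w$ in $\bR^{\ell(w)}$ if $w\in W^\sigma$, and misses it otherwise.

\subsection{An Euler characteristic}
\begin{lemma}\label{euler}
If $F\in\cM^0$ has finite-dimensional stalks, then the Euler characteristic of $(\Xi*F)_{x_0}$ is divisible by $m$.
\end{lemma}
\begin{proof}
For a union of orbits $O$, put $\eta(O)=\sum_{w\in W}(-1)^{\ell(w)}\chi_c(C_w\cap O)$. By \eqref{stalk} it suffices to show that $m$ divides $\eta(O)$ for every orbit. We have $\eta(O_0)=m$. If $O$ is a union of lines of type $s$, then the terms for $w$ and $ws$ cancel, so $\eta(O)=0$.

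We use induction on the dimension of an orbit $O\neq O_0$. If $O$ has a compact simple root, then $\eta(O)=0$. If it has a complex simple root with $\bar\alpha<0$, then $\eta(O)=-\eta(O')$, where $O'$ is the small class. In the remaining case, the set $\Sigma$ of simple roots with $\bar\alpha<0$ is nonempty and consists of noncompact roots. Fix $\alpha\in\Sigma$. Let $O'$ be the small class and $O''$ the orbit of the other disc. The center of that disc is the Borel subgroup obtained by applying $s_\alpha$.

Suppose that $\langle\beta,\check\alpha\rangle$ is odd for some $\beta\in\Sigma$. Noncompactness is a $\bZ/2$-grading of the roots with $\bar\beta=-\beta$, so $s_\alpha\beta$ is a compact simple root for $O''$. Thus $O''\neq O$ and $\eta(O'')=0$, whence $\eta(O)=-\eta(O')$.

Otherwise $\check\alpha(-1)$ lies in $T'=\bigcap_{\beta\in\Sigma}\ker\beta$. Since $G$ is adjoint, the simple roots outside $\Sigma$ form a basis of the characters of $T'$. Conjugation preserves the monoid which they span, so it permutes them. By Hilbert's Theorem 90, $\check\alpha(-1)=z\bar z^{-1}$ for some $z\in T'(\bC)$. The standard representative $\dot s$ of $s_\alpha$ in the complexification of $\on{SU}(1,1)$ has conjugate $\dot s\,\check\alpha(-1)$. So $\dot sz\in G(\bR)$. Thus $O''=O$, and again $\eta(O)=-\eta(O')$.
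\end{proof}

\subsection{A projective object}
Put $\Pi=\Xi*E_0$. The costalk of $\nabla_{w_0}*F$ at $x_0$ is a shift of $\Gamma(C_{w_0},F)$. A regular one-parameter subgroup of $T(\bR)$ contracts $C_{w_0}$ to the opposite Borel subgroup, which lies in $O_0$. So $\Hom(\Delta_{w_0}*E_0,F)$ is a shift of $F_{x_0}$. For $F=\Delta_{w_0}*E_0$ both complexes lie in degree zero, so the shift is zero. Since $\Xi*\Delta_{w_0}\is\Xi$, we get
\begin{equation}\label{proj}
\Hom(\Pi,F)\is(\Xi*F)_{x_0}.
\end{equation}

\begin{lemma}\label{simple}
Every simple module over $H^0\End(\Pi)$ has the form $\Hom(\Pi,F)$, where $F\in\cM^0$ has finite-dimensional stalks.
\end{lemma}
\begin{proof}
Restriction to a closed union of strata commutes with limits. So it has a left adjoint, besides its fully faithful right adjoint. Its kernel consists of the extensions by zero from the open complement. This is a recollement in which the usual roles of open and closed are exchanged. Glue the standard $t$-structures of the strata, shifted by $n(x)$, along these recollements \cite[Section 1.4]{BBD}. We get a $t$-structure on $\cM^0$, compatible with filtered colimits, whose coconnective part is $\cM^0\cap\cM^{\geq0}$. The stalk at the closed orbit is $t$-exact.

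The simple objects of the heart are the intermediate extensions of the simple $R_x$-modules \cite[Proposition 1.4.26]{BBD}. They have finite-dimensional stalks. Indeed, an object has this property exactly when it is compact and $S$ acts on it through a finite-dimensional quotient. All functors of the recollements preserve such objects, and hence so do the truncations.

The functor $\Xi*(-)$ is self-adjoint and left $t$-exact, so it is $t$-exact. By \eqref{proj} and Lemma \ref{exact}, $\Pi$ is a compact projective object of the heart. Let $M$ be a simple right $\End(\Pi)$-module. Form $M\otimes_{\End(\Pi)}\Pi$ in the heart, and divide by its largest subobject killed by $\Hom(\Pi,-)$. The quotient $F$ is simple, and $\Hom(\Pi,F)=M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{matrix}]
We have $A=\Hom(\Pi,E_0)\is(\Xi*E_0)_{x_0}$. By \eqref{stalk}, $(\Delta_w*E_0)_{x_0}$ is a free $R$-module of rank one in degree zero for $w\in W^\sigma$, and vanishes for other $w\in W$. So $A$ lies in degree zero and is free of rank $m$ over $R$. By Proposition \ref{functor} it is an $R_0$-algebra, projective of rank $m^2$.

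By \eqref{monads}, $\End(\Pi)=A\otimes_{S^W}S$. Every simple $A$-module extends to this algebra, by extending its central character from $S^W$ to $S$. By Lemmas \ref{simple} and \ref{euler}, its dimension is at least $m$. Hence the fiber of $A$ at every maximal ideal of $R_0$ is a matrix algebra, and $A$ is Azumaya.

The Brauer group of the polynomial ring $R_0$ is trivial. So $A\is\End_{R_0}(P)$, with $P$ projective of rank $m$. As a module over the regular ring $R\subset A$, it is maximal Cohen-Macaulay of rank one, hence invertible. Since $R$ is a Laurent polynomial ring, $P\is R$.
\end{proof}

\section{Main results}
\subsection{}
Choose an idempotent in $A=\End_{R_0}(R)$ which projects onto $R_0$. By Proposition \ref{functor}(2), it cuts out a direct summand of $\se\circ\pi^*$. This is a $\QCoh(\sG)$-linear functor
\[\Psi:\QCoh(\sY)\to\cC.\]
The object $\Wh=\Psi(\cO)$ is compact. Proposition \ref{matrix} shows that $\End(\Wh)=R_0$, and that the action of $R$ gives an isomorphism
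\begin{equation}\label{Wh}
R\otimes_{R_0}\Wh\is e_0.
\end{equation}

\begin{thm}\label{main 1}
The functor $\Psi$ is an equivalence, and $\Psi\circ\pi_*\is\Av\circ\Eis$.
\end{thm}
\begin{proof}
Consider the map of $\QCoh(\sG)$-linear functors
\[\phi:\Psi\pi_*\to\se\,\pi^*\pi_*\to\se.\]
By Lemma \ref{alteration}(2), its value on $\cO$ is \eqref{Wh}. The bundles $V\otimes\cO$ generate $\QCoh(\sY)$, so $\phi\pi^*$ is an isomorphism. By \eqref{ambi}, so is $\phi\pi^!$. Define $\phi'$ as the composite
\[\se\longrightarrow\se\,\pi^!\pi_*\xrightarrow{\ (\phi\pi^!\pi_*)^{-1}\ }\Psi\pi_*\pi^!\pi_*\longrightarrow\Psi\pi_*.\]
Naturality of $\phi$ and the triangle identity for $(\pi_*,\pi^!)$ give $\phi'\phi=\on{id}$. Thus $\Psi\pi_*\cO(\mu)$ is a direct summand of $e_\mu$.

This summand is nonzero. Indeed, $\cF=\pi_*\cO(\mu)$ is perfect of rank $m$. So $\cO$ is a retract of $\cF^\vee\otimes\cF$, which lies in the thick subcategory generated by the $V\otimes\cF$. If $\Psi(\cF)$ were zero, then $\Wh$ would be zero.

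By Proposition \ref{Eis}(4), $\phi$ is therefore an isomorphism on $\cO(\mu)$ for strictly dominant $\mu$. The objects $V\otimes\cO(\mu)$ with such $\mu$ generate $\QCoh(\tY)$, because $\dB\sigma$ is affine and the positive powers of an ample bundle generate $\QCoh(\dG/\dB)$. So $\phi$ is an isomorphism. By Proposition \ref{generation}(1), the image of $\Psi$ generates $\cC$.

It remains to prove full faithfulness. The functor
\[\cF\mapsto\on{Cone}\bigl(\Gamma(\sY,\cF)\to\Hom(\Wh,\Psi\cF)\bigr)\]
is continuous, so it equals $\Gamma(\sY,\cQ\otimes\cF)$ for some $\cQ\in\QCoh(\sY)$. By \eqref{coconn}, its values on the $V\otimes\cO$ lie in degrees $\geq-1$. So $\cQ$ is bounded below. The functor vanishes on $\cO$, and hence on $\pi_*\cO$. For nonzero dominant $\mu$, both terms of the cone vanish on $\pi_*\cO(\mu)$, by Lemma \ref{alteration}(1) and Proposition \ref{Eis}(3). So $\cQ=0$ by Lemma \ref{alteration}(3). Since $\Psi$ is $\Rep\dG$-linear and the $V\otimes\cO$ generate, $\Psi$ is fully faithful.
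\end{proof}

\subsection{The full category}
By Theorem \ref{main 1}, the functor \eqref{tau} becomes an $\cH$-linear functor
\[\tau:\cM\to\QCoh(\sB\times_\sG\sY)=\QCoh(\Loc).\]
Under it, $\Av$ is direct image to $\sY$. The object $\tau E_0$ is the kernel of pullback to $\tY$ followed by $\pi_*$. So $\tau E_0\is i_*\cO$, and $\tau E_\mu\is i_*\cO(\mu)$.

\begin{lemma}\label{bounded}
For compact $F,F'\in\cM$, the map $\Hom(F,F')\to\Hom(\tau F,\tau F')$ is an isomorphism.
\end{lemma}
\begin{proof}
We claim that $\Hom(Z_V*F,F')$ is bounded below uniformly in $V$. For $F=E_0$ this follows from Proposition \ref{Eis}(2), since a shift of $F'$ lies in $\cM^{\geq0}$. By centrality and rigidity it follows for $F=h*E_0$ with $h$ compact. By Proposition \ref{generation}(2) it holds for all compact $F$.

Let $\cF\in\IndCoh(\St)$ represent the functor $h\mapsto\Hom(h*F,F')$. By Section \ref{generic}, we must show that $\Hom(\kappa,\cF)=0$. For this it suffices that $\cF$ be bounded below.

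Let $j:Z/\dG\to\St$ be a reduced closed substack, and let $\cF_Z$ be the image of $j^!\cF$ in $\QCoh(Z)$. The variety $Z$ is projective over the affine variety $\dG$. Let $\cO(1)$ be an equivariant very ample bundle on it. Apply the claim to $j_*\cO(-k)*F$ and sum over the irreducible $V$. This shows that $\Gamma(Z,\cF_Z(k))$ is bounded below for each $k$. By Beilinson's resolution, $\cF_Z$ is bounded below. On a smooth stack $\IndCoh=\QCoh$. So the $!$-restriction of $\cF$ to each member of a finite smooth stratification of $\St$ is bounded below, and hence so is $\cF$.
\end{proof}

\begin{lemma}\label{spectral}
The objects $h*i_*\cO$ with $h\in\Coh(\St)$ generate $\IndCoh(\Loc)$.
\end{lemma}
\begin{proof}
Put $\Loc'=\sB\times_\sG\tY$. The map $f:\Loc'\to\St$ is affine and quasi-smooth, the map $g:\Loc'\to\Loc$ is projective, and $h*i_*\cO=g_*f^*h$. We use two results on singular support \cite[Sections 7.6, 7.8 and 8.4]{AG}. First, the image of $f^*$ generates the subcategory whose singular support $\mathcal N'$ consists of the pullbacks of the singular covectors of $\St$. Second, the image of this subcategory under $g_*$ generates $\IndCoh(\Loc)$, provided that each singular covector of $\Loc$ pulls back into $\mathcal N'$ at some point of the fiber of $g$.

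Identify $\check{\mathfrak g}$ with its dual. A singular covector of $\St$ at $(s,\dB',\dB'')$ is an element of $\check\fn'\cap\check\fn''$ fixed by $s$. A singular covector of $\Loc$ at $(y,\dB')$ is an element $\xi\in\check\fn'$ with $\Ad(y)\xi=-\xi$. So we need a Borel subgroup $\dB''$, normalized by $y$, with $\xi\in\check\fn''$. The Jacobson-Morozov parabolic of $\xi$ is normalized by $y$ and has $\xi$ in its nilradical. It contains a Borel subgroup normalized by $y$, by \cite[Theorem 7.2]{St}.
\end{proof}

\begin{thm}\label{main 2}
The functor $\tau$ identifies the compact objects of $\cM$ with $\Coh(\Loc)$. It therefore induces an equivalence of $\cH$-module categories
\[\Shv_{\mathcal N}(\Bun)\is\IndCoh(\Loc),\]
which sends $E_\mu$ to $i_*\cO(\mu)$ and $\oblv(\Wh)$ to $\cO_{\Loc}$.
\end{thm}
\begin{proof}
Let $F$ be compact. The direct image of $\tau F\otimes\cO(\mu)$ under the projective map $\Loc\to\sY$ is $\Av(J_\mu*F)$. It is compact, hence coherent, for every $\mu$. By Beilinson's resolution, $\tau F$ is coherent. By Lemma \ref{bounded}, $\tau$ identifies the compact objects with a thick subcategory of $\Coh(\Loc)$. This subcategory contains all $h*i_*\cO$ with $h$ coherent, so it is everything by Lemma \ref{spectral}. Passing to ind-completions gives the equivalence. Finally, $\tau\circ\oblv$ is pullback along $\Loc\to\sY$, so $\oblv(\Wh)$ goes to $\cO_{\Loc}$.
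\end{proof}

Corollary \ref{flag} follows, because extension by zero from an open substack is fully faithful, and a constructible complex on finitely many strata is compact. The object $\oblv(\Wh)$ is a summand of $\Xi*E_0\in\cM^0$, and its endomorphism ring is $R_0\otimes_{S^W}S$ by \eqref{monads}.

\end{document}
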